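\documentclass[parskip=never,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PSh}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sq}{\mathbf{Sq}}
\newcommand{\Cu}{\mathbf{Cu}}
\newcommand{\Adj}{\mathrm{Adj}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nat}{Nat}
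\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator*{\colim}{colim}

\title{Rotating $(\infty,2)$-categories with adjoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the symmetries of the theory of $(\infty,2)$-categories with adjoints. Our main theorem states that its space of autoequivalences is the orthogonal group $O(2)$, with a full rotation acting by double adjoints. This proves the case $n=2$ of the conjecture, going back to Lurie, that the symmetry group of $(\infty,n)$-categories with adjoints is $PL(n)$. The action is built from the square functor of Gaitsgory and Rozenblyum, and no form of the cobordism or tangle hypothesis is used.

Moreover, we construct an action of $O(3)$ on the $\infty$-category of $(\infty,3)$-categories with adjoints.

The main technical input for the upper bound is that freely adjoining adjoints to an arbitrary $(\infty,2)$-category is locally fully faithful.
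\end{abstract}

\tableofcontents

\section{Introduction}

Reversing the $k$-morphisms of every $(\infty,n)$-category, for $k$ in a given subset of $\{1,\dots,n\}$, is a symmetry of the theory. By theorems of To\"en \cite{Toen} for $n=1$ and of Barwick and Schommer-Pries \cite{BSP} in general, there are no others: the space of autoequivalences is the discrete group $(\Z/2)^n$.

The situation should be different for the full subcategory $\A_n$ of $(\infty,n)$-categories \emph{with adjoints}, in which every $k$-morphism with $0<k<n$ has a left and a right adjoint. Here a string diagram can be turned as well as reflected, and two questions arise.
\begin{itemize}
\item Does turning diagrams define a coherent action of a continuous group on $\A_n$?
\item Does $\A_n$ have any further symmetries?
\end{itemize}
Lurie sketches an action of $O(n)$ as a consequence of the tangle hypothesis \cite[\S4.4]{TFT}. Following him, the authors of \cite{Dagger} conjecture that
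\[
\Aut(\A_n)\simeq PL(n),
\]
and they base their definitions of pivotal and dagger higher categories on this statement. Recall that $PL(n)\simeq O(n)$ for $n\leq 3$. The case $n=1$ is To\"en's theorem, so $n=2$ is the first case in which a continuous group appears.

The closest result known to us is due to Ayala and Francis \cite{AF}, who construct a functorial action of the loop group $\Omega O(n)$ on each rigid $E_{n-1}$-monoidal higher category. For $n=2$ this is the action of $\Z$ by double duals. We are not aware of an earlier proof of the conjecture for any $n\geq2$. In this work:
\begin{enumerate}
\item We construct an action of $O(2)$ on $\A_2$ and show that it accounts for all symmetries (Theorem \ref{intro:main}).
\item We show that adjoining adjoints creates no new 2-morphisms between old 1-morphisms (Theorem \ref{intro:ff}).
\item We construct an action of $O(3)$ on $\A_3$ (Theorem \ref{intro:three}).
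\end{enumerate}
We do not show that $O(3)$ is the whole of $\Aut(\A_3)$, and we make no claim for $n\geq4$.

\subsection{Rotations and the square functor}

Our main result appears in the text as Theorem \ref{thm:main}.

\begin{thmintro}\label{intro:main}
There is an equivalence
\[
BO(2)\xrightarrow{\ \simeq\ } B\Aut(\A_2).
\]
A reflection acts by reversing 2-morphisms. A generator of $\pi_1O(2)$ acts by a natural automorphism of the identity functor which sends every 1-morphism $f$ to its double right adjoint $f^{RR}$.
\end{thmintro}

The difficulty in constructing the action is that $BO(2)$ has cells in infinitely many dimensions, each of which calls for a coherence. We avoid writing any of them down. Our starting point is Abell\'an's theorem \cite{Abellan}, conjectured in \cite{GR}, that the square functor embeds $(\infty,2)$-categories fully faithfully in bisimplicial spaces. We think of the two simplicial directions as two lines through the origin of the plane. Given $N$ lines and a choice of half-plane, the $N$-fold Gray tensor product gives a similar embedding in $N$-simplicial spaces. On $\A_2$, the calculus of mates shows that the \emph{essential image} of this embedding does not depend on the half-plane.

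Being a full subcategory is a property, so these images form a local system on a category of line configurations with no further work. The classifying space of that category is $BO(2)$.

\subsection{Freely adjoining adjoints}

To bound $\Aut(\A_2)$ from above we need some control over the left adjoint $L$ to the inclusion of $\A_2$ in all $(\infty,2)$-categories. The following is Theorem \ref{thm:ff}.

\begin{thmintro}\label{intro:ff}
For every $(\infty,2)$-category $T$, the unit $T\to LT$ is fully faithful on mapping $\infty$-categories.
\end{thmintro}

Statements of this kind were proved by Dawson, Par\'e and Pronk for ordinary categories \cite{DPP} and by Delpeuch for ordinary monoidal categories \cite{Delpeuch}. Riva and Rovelli \cite{RR} give a model for adjoining right adjoints to an $(\infty,1)$-category. These works describe the free construction explicitly, which our proof does not need to do.

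Rigid monoidal $\infty$-categories are the pointed objects of $\A_2$ whose space of objects is connected. This description only involves the terminal object, so it is invariant under autoequivalences. Theorems \ref{intro:main} and \ref{intro:ff} therefore have the following consequence.

\begin{corintro}
The group $O(2)$ acts on the $\infty$-category of rigid monoidal $\infty$-categories, with a full rotation acting by double duals. Every monoidal $\infty$-category embeds fully faithfully in its rigid envelope.
\end{corintro}

\subsection{Dimension three}

An $(\infty,3)$-category $T$ is determined by the $(\infty,2)$-categories $\iota_2(T^{[a]})$ of chains of $a$ arrows in $T$, lax transformations and modifications. In Theorem \ref{thm:three} we combine Theorem \ref{intro:main} with the symmetries of a cube to obtain the following.

\begin{thmintro}\label{intro:three}
There is an action of $O(3)$ on $\A_3$ for which the fully faithful functor
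\[
\A_3\longrightarrow\Fun(\Delta^{\op},\A_2),\qquad T\mapsto\iota_2(T^{[\bullet]})
\]
is $O(1)\times O(2)$-equivariant. Here $O(1)$ acts by reversing simplices and $O(2)$ acts as in Theorem \ref{intro:main}.
\end{thmintro}

\subsection{Organization of the paper}

Section \ref{sec:prelim} states the results that we quote from the literature. In Section \ref{sec:action} we construct the action of $O(2)$ and compute the effect of a full rotation. Section \ref{sec:free} concerns free adjoints and is independent of Section \ref{sec:action}. The two are combined in Section \ref{sec:aut} to prove Theorem \ref{intro:main}. Section \ref{sec:three} treats dimension three.

\section{Preliminaries}\label{sec:prelim}

From now on, $n$-category means $(\infty,n)$-category, and $\Cat_n$ is the $\infty$-category of small $n$-categories. We write $\iota_kT$ for the maximal sub-$k$-category of $T$ and $\PSh(-)$ for presheaves of spaces. The dualities $T^{\op}$ and $T^{\co}$ reverse 1-morphisms and 2-morphisms respectively. A functor is \emph{locally fully faithful} if it is fully faithful on all mapping categories.

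We denote by $D_2$ the free 2-morphism $f\Rightarrow g\colon x\to y$ and by $\partial D_2$ the underlying pair of parallel arrows. A strict 2-category is \emph{gaunt} if its only invertible cells are identities. Gaunt 2-categories form a full subcategory of $\Cat_2$, and mapping spaces into them are sets. Joyal's category $\Theta_2$ consists of gaunt 2-categories whose mapping categories are posets. It is dense in $\Cat_2$, and each of its objects is a colimit of the globes $[0]$, $[1]$, $D_2$ that it contains \cite{Rezk,BSP}.

\begin{remark}\label{rem:wedge}
Let $B$ be a gaunt 2-category with a chosen object $b_0$, and let $D$ be $[1]$ or $D_2$, with source $x$ and target $y$. The pushout $D\vee B$ which identifies $y$ with $b_0$ is obtained from $B$ by adding the object $x$, with mapping categories $D(x,y)\times B(b_0,b)$. In particular it is gaunt. The same holds for $B\vee D$.
\end{remark}

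\subsection{The Gray tensor product and the square functor}

The Gray tensor product $\otimes$ is a biclosed monoidal structure on $\Cat_2$ with unit $[0]$. Its various constructions agree \cite{Abellan,LR}. We orient the 2-morphism of $[1]\otimes[1]$ from the path which moves first in the first factor to the other path. The two internal homs are denoted by
\[
\Map(Y,T^X)\simeq\Map(X\otimes Y,T)\simeq\Map(X,\langle Y,T\rangle).
\]
Note that $T^{X\otimes Y}\simeq(T^X)^Y$.

\begin{theorem}[{\cite[Corollary 7.11]{Maehara}}]\label{thm:maehara}
An iterated Gray tensor product of objects of $\Theta_2$ is gaunt and agrees with the strict Gray tensor product.
\end{theorem}

\begin{theorem}[\cite{Abellan}]\label{thm:sq}
The square functor
\[
\Sq\colon\Cat_2\to\PSh(\Delta^2),\qquad \Sq(T)_{a,b}=\Map([a]\otimes[b],T),
\]
is fully faithful.
\end{theorem}

Here and below, $\Delta^N$ denotes the $N$-fold product of the simplex category.

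In this paper a \emph{double category} is a bisimplicial space $Q$ which is a complete Segal space in each variable. The points of $Q_{0,1}$ and $Q_{1,0}$ are its vertical and horizontal arrows. A \emph{companion} of a vertical arrow is a horizontal arrow with the same endpoints, related to it by two squares whose vertical and horizontal composites are identities. Maps of double categories preserve companions, and vertical arrows with companions are closed under composition \cite[Remark 3.9]{LR}.

\begin{theorem}[{\cite[Theorem A]{LR}, building on \cite{Ruit}}]\label{thm:comp}
Let $Q$ be a double category. The restriction maps
\[
Q_{0,k}\longleftarrow\Map(\Sq[k],Q)\longrightarrow Q_{k,0}
\]
are monomorphisms. The image of the first consists of the chains all of whose arrows have companions. The image of the second consists of the chains all of whose arrows are companions.
\end{theorem}

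\subsection{Adjoints}

Let $\Adj$ be the free adjunction, which is a gaunt 2-category.

\begin{theorem}[\cite{RV}]\label{thm:rv}
For every 2-category $T$, restriction to the left adjoint is a monomorphism $\Map(\Adj,T)\to\Map([1],T)$. Its image consists of the 1-morphisms which have a right adjoint.
\end{theorem}

\begin{theorem}[\cite{Haugseng}]\label{thm:haugseng}
Consider a 1-morphism of $\langle[1],T\rangle$ given by a commutative square in $T$. If its two components have right adjoints in $T$, then it has a right adjoint in $\langle[1],T\rangle$.
\end{theorem}

We abbreviate $\A=\A_2$. By Theorem \ref{thm:rv} and its dual, $\A\subset\Cat_2$ is the subcategory of objects which are local for the two maps $[1]\to\Adj$. We write $L$ for the localisation functor. The subcategory $\A$ is closed under limits and coproducts.

For a 1-morphism $f$ in an object of $\A$, we write $f_i$ with $i\in\Z$ for its iterated adjoints. Thus $f_0=f$ and $f_i\dashv f_{i+1}$.

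\section{Cubes and the action of \texorpdfstring{$O(2)$}{O(2)}}\label{sec:action}

\subsection{The cube functors}

\begin{definition}
For $N\geq2$ we define $\Cu_N\colon\Cat_2\to\PSh(\Delta^N)$ by
\[
\Cu_N(T)_{a_1,\dots,a_N}=\Map([a_1]\otimes\dots\otimes[a_N],T).
\]
\end{definition}

The case $N=3$ of the next proposition was conjectured in \cite{GR} and proved in \cite{Loubaton}.

\begin{proposition}\label{prop:cubes}
The functor $\Cu_N$ is fully faithful for every $N\geq2$.
\end{proposition}

\begin{proof}
Let $\Gamma\colon\Cat_2\to\Fun(\Delta^{\op},\Cat_2)$ be the functor $T\mapsto T^{[\bullet]}$. The functor $\Cu_N$ is obtained by applying $\Gamma$ levelwise $N-2$ times and then applying $\Sq$ levelwise. By Theorem \ref{thm:sq} it suffices to show that $\Gamma$ is fully faithful.

The map $\Map(T,S)\to\Map(\Gamma T,\Gamma S)$ has the retraction $e\mapsto e_0$. We must show that $e\simeq\Gamma(e_0)$, naturally in $e$. Consider the cosimplicial 2-category $Z^k=\langle T^{[k]},S\rangle$, for which
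\[
\Map(X,Z^k)\simeq\Map(T^{[k]},S^X).
\]
Simplicial maps $\Gamma T\to\Gamma S$ are the same as cosimplicial maps $[\bullet]\to Z^\bullet$. Given such a map $e$, we obtain a cosimplicial map $\Sq[\bullet]\to\Sq(Z^\bullet)$ by sending $\varphi\colon[a]\otimes[b]\to[k]$ to the composite
\[
T^{[k]}\xrightarrow{\ \varphi^*\ }(T^{[a]})^{[b]}\xrightarrow{\ (e_a)^{[b]}\ }(S^{[a]})^{[b]}.
\]
Its restriction to $b=0$ is $e$, and its restriction to $a=0$ is $\Gamma(e_0)$. By Theorem \ref{thm:sq}, every cosimplicial map $\Sq[\bullet]\to\Sq(Z^\bullet)$ is of the form $\Sq(g)$ for a contractible choice of $g$. Both restrictions of $\Sq(g)$ are $g$, and the claim follows.
\end{proof}

\subsection{Mates}

The next statement is a form of the mate correspondence of \cite{GR,HHLN,AGH}. We include a proof because we rely on its naturality in all variables.

\begin{proposition}\label{prop:mates}
There is an equivalence
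\[
\mu\colon\Map(X\otimes[k],T)\xrightarrow{\ \simeq\ }\Map([k]^{\op}\otimes X,T),
\]
natural in $X\in\Cat_2$, $[k]\in\Delta$ and $T\in\A$. It is the identity for $k=0$. For $X=[0]$ and $k=1$ it sends a 1-morphism to its right adjoint.
\end{proposition}

\begin{proof}
For any 2-category $T$, consider the double category
\[
P^X(T)_{a,b}=\Map([a]^{\op}\otimes X\otimes[b],T).
\]
We claim that for $T\in\A$ and $P=P^X(T)$, both maps $P_{0,1}\leftarrow\Map(\Sq[1],P)\to P_{1,0}$ are equivalences. Theorem \ref{thm:comp} then shows that both maps $P_{0,k}\leftarrow\Map(\Sq[k],P)\to P_{k,0}$ are equivalences, and we let $\mu$ be the resulting composite. For $X=[0]$, the two squares of a companionship are the unit and counit of an adjunction, which gives the last assertion.

The functor $X\mapsto P^X(T)$ sends colimits to limits, so the class of $X$ for which the claim holds is closed under colimits and retracts. We may therefore assume that $X=D_2$. We show that every vertical arrow has a companion. The proof that every horizontal arrow is a companion is symmetric, using left adjoints.

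First let $B$ be a gaunt 2-category. By Theorem \ref{thm:maehara}, $P^X(B)$ is a strict double category with the following description.
\begin{itemize}
\item A vertical arrow $\alpha$ from $F$ to $G$ is a transformation with components $\alpha_x\colon Fx\to Gx$ and 2-morphisms $\alpha_yF(u)\Rightarrow G(u)\alpha_x$.
\item A horizontal arrow from $F$ to $G$ is a transformation with components $\rho_x\colon Gx\to Fx$ and 2-morphisms $F(u)\rho_x\Rightarrow\rho_yG(u)$.
\end{itemize}
Suppose that the components of $\alpha$ have right adjoints. By the classical calculus of mates \cite{KS}, these adjoints and the mates of the 2-morphisms of $\alpha$ form a horizontal arrow. The units and counits exhibit it as a companion of $\alpha$.

Now let $T\in\A$ and let $\alpha$ be a vertical arrow of $P^X(T)$. It is the image of the tautological vertical arrow of $P^X(D_2\otimes[1])$, and $D_2\otimes[1]$ is gaunt. Denote the source and target of the tautological arrow by $F$ and $G$, and its two components by $s\colon Fx\to Gx$ and $t\colon Fy\to Gy$. It factors as
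\[
F\xrightarrow{\ \delta\ }tF\xrightarrow{\ \beta\ }Gs\xrightarrow{\ \gamma\ }G,
\]
where $tF$ and $Gs$ are the whiskered 2-morphisms. The arrows $\delta$ and $\gamma$ are strictly natural, with components $(\id,t)$ and $(s,\id)$. The arrow $\beta$ has identity components and carries the 2-morphisms of the tautological arrow.

By the previous paragraph, $\beta$ has a companion. The arrow $\delta$ comes from $P^X(D_2\vee[1])$. Since the image of $t$ in $T$ has a right adjoint, the functor $D_2\vee[1]\to T$ extends to $D_2\vee\Adj$. This 2-category is gaunt by Remark \ref{rem:wedge}, so $\delta$ acquires a companion there, and hence in $P^X(T)$. The same argument applies to $\gamma$, using $\Adj\vee D_2$. Thus $\alpha$ is a composite of arrows with companions.
\end{proof}

\subsection{The category of fans}

The following category is a variant of Connes's cyclic category and of the dihedral crossed simplicial groups \cite{DK}.

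\begin{definition}
A \emph{fan} is a finite subset $E\subset S^1$ with $E=-E$ and $|E|=2N\geq4$. We think of it as a configuration of $N$ lines in the plane. Let $\Emb(E)$ be the space of maps $E\to S^1$ which extend to a homeomorphism of $S^1$ commuting with $-1$. A \emph{morphism of fans} $E\to E'$ is an element of $\Emb(E)$ with image in $E'$. We denote the ordinary category of fans by $\F$.
\end{definition}

For a nonempty finite subset $S=-S$ of $S^1$, let $\Emb_S(E)\subset\Emb(E)$ be the open subspace of maps which avoid $S$. Both $\Emb$ and $\Emb_S$ are functors on $\F^{\op}$. The square fan $E_2=\{\pm1,\pm i\}$ has as its automorphism group the dihedral group $O(1)\wr\Sigma_2\subset O(2)$.

\begin{lemma}\label{lem:fans}
The spaces $\colim_{\F^{\op}}\Emb_S$ and $\colim_{\F^{\op}}\Emb$ are contractible. There is an equivalence $|\F|\simeq BO(2)$ whose restriction to $B\Aut(E_2)$ is induced by the inclusion of the dihedral group.
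\end{lemma}

\begin{proof}
Suppose that $S$ has $2m$ elements. The components of $\Emb_S(E)$ are contractible. A component records which points lie in each of $m$ consecutive arcs of $S^1\setminus S$, and in which order. Hence the first colimit is the classifying space of the category of $m$-tuples of finite linear orders with at least two elements in total, and of order-preserving injections. Appending two elements to the first order is an endofunctor of this category. It receives natural transformations from the identity and from a constant functor, so the classifying space is contractible.

For a given point of $\Emb(E)$, the sets $S$ that it avoids form a nonempty poset closed under unions. By the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}, we have $\Emb(E)\simeq\colim_S\Emb_S(E)$, naturally in $E$. So the second colimit is the classifying space of the poset of all $S$, which is contractible.

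Finally, $O(2)$ acts on the functor $\Emb$. As an $O(2)$-space, $\Emb(E)$ is the product of $O(2)$ with the open simplex of angles between consecutive points. Therefore
\[
|\F|\simeq\colim_{\F^{\op}}\bigl(\Emb_{hO(2)}\bigr)\simeq\bigl(\colim_{\F^{\op}}\Emb\bigr)_{hO(2)}\simeq BO(2).
\]
The orbit of the inclusion $E_2\subset S^1$ is an equivalence $O(2)\to\Emb(E_2)$, on which $\Aut(E_2)$ acts by right multiplication. This proves the last claim.
\end{proof}

\subsection{The action}

\begin{definition}
For a fan $E$, let $\Delta^E$ be the category of families $(I_e)_{e\in E}$ of nonempty finite linear orders with $I_{-e}=I_e^{\op}$. Extending families by one-point orders makes $\Delta^E$ covariant in $E$. Thus $E\mapsto\PSh(\Delta^E)$ is a functor on $\F^{\op}$.

A \emph{chart} of $E$ is a list $c=(e_1,\dots,e_N)$ of $N$ consecutive points, read in either cyclic direction. It identifies $\Delta^E$ with $\Delta^N$, and so gives a fully faithful functor
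\[
\Cu_c\colon\A\to\PSh(\Delta^E),\qquad\Cu_c(T)(I)=\Map(I_{e_1}\otimes\dots\otimes I_{e_N},T).
\]
\end{definition}

\begin{proposition}\label{prop:local}
The essential image $\C(E)$ of $\Cu_c$ does not depend on $c$. Every morphism of fans $j\colon E\to E'$ induces an equivalence $j^*\colon\C(E')\to\C(E)$.
\end{proposition}

\begin{proof}
Any two charts are related by a sequence of reversals and of \emph{shifts}
\[
(e_1,\dots,e_N)\mapsto(-e_N,e_1,\dots,e_{N-1}).
\]
If $c'$ is the shift of $c$, then Proposition \ref{prop:mates}, applied to $X=I_{e_1}\otimes\dots\otimes I_{e_{N-1}}$, gives an equivalence $\mu\colon\Cu_c\simeq\Cu_{c'}$. If $c'$ is the reverse of $c$, then $\Cu_{c'}(T)\simeq\Cu_c(T^{\co})$, because $(-)^{\co}$ reverses the order of a strict Gray tensor product and fixes ordinals. This proves the first claim.

A chart $c'$ of $E'$ restricts to a chart $c$ of $E$, and $j^*\Cu_{c'}\simeq\Cu_c$ since $[0]$ is the unit. The second claim follows.
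\end{proof}

Thus $E\mapsto\C(E)$ is a subfunctor of $E\mapsto\PSh(\Delta^E)$ which inverts every morphism. By Lemma \ref{lem:fans} it is a local system on $BO(2)$. We identify its fibre $\C(E_2)$ with $\A$ by means of $\Sq$.

\begin{theorem}\label{thm:action}
The resulting map $BO(2)\to B\Aut(\A)$ has the following properties.
\begin{enumerate}
\item The dihedral group acts on $\Sq(\A)\subset\PSh(\Delta^2)$ by permuting and reversing the two coordinates. In particular, the reflection which exchanges them acts by $T\mapsto T^{\co}$.
\item A generator of $\pi_1O(2)$ acts by a natural automorphism of $\id_{\A}$ which sends every 1-morphism $f$ to $f_2=f^{RR}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first claim follows from Lemma \ref{lem:fans} and the construction.

The pullback of our local system to the contractible space $\colim\Emb$ is trivial. A trivialisation consists of equivalences $C_x\colon\A\to\C(E)$ which depend continuously on $x\in\Emb(E)$ and are compatible with morphisms of fans. The action of $g\in O(2)$ is obtained by comparing $C_x$ with $C_{gx}$.

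Let $S=\{\pm1\}$. A point $x\in\Emb_S(E)$ has a preferred chart $c(x)$, which lists the points in the upper half-plane counterclockwise. These charts are compatible with restriction, so the functors $\Cu_{c(x)}$ trivialise the local system over $\colim\Emb_S$. This space is contractible too, so we may choose the trivialisation with $C_x=\Cu_{c(x)}$ on $\Emb_S$.

Now take a fan $E$ with three lines and rotate $x$ counterclockwise through a full turn. The preferred chart changes by a shift $c\mapsto c'$ each time a line crosses the horizontal axis, and the crossing gives an equivalence $\Cu_c\simeq\Cu_{c'}$. The other two lines form a fan $E_0$ which avoids $S$ during the crossing. So this equivalence restricts to the identity on $E_0$. The equivalence $\mu$ has the same property, since it is the identity for $k=0$. As $\C(E)\to\C(E_0)$ is an equivalence, the two agree.

The full turn therefore acts as a composite of six copies of $\mu$. Consider the arrows in the direction of one fixed line. They are unchanged when another line crosses the axis. They are replaced by their right adjoints on the two occasions when the fixed line crosses it.
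\end{proof}

\section{Freely adjoining adjoints}\label{sec:free}

\subsection{Local full faithfulness}

\begin{theorem}\label{thm:ff}
For every 2-category $T$, the unit $T\to LT$ is locally fully faithful.
\end{theorem}

\begin{proof}
Choose a representative of each 1-morphism of $T$, and let $j\colon T\to T^+$ be obtained by attaching a copy of $\Adj$ along each of them as the left adjoint. By Theorem \ref{thm:rv}, a functor out of $T$ extends to $T^+$ if and only if it sends all 1-morphisms to left adjoints, and the extension is then unique.

The 2-category $LT$ is the colimit of a sequence in which this construction alternates with its dual. Mapping categories commute with filtered colimits, so it suffices to show that $j$ is locally fully faithful.

Let $\mathcal K$ be the large 2-category of presentable $\infty$-categories and colimit-preserving functors. Fix $c\in T$ and define functors
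\[
M\colon T\to\mathcal K,\quad M(x)=\PSh(T(c,x)),\qquad\quad N\colon T^+\to\mathcal K,\quad N(x)=\PSh(T^+(c,x)),
\]
on which 1-morphisms act by left Kan extension. All the functors $M(u)$ and $N(u)$ are left adjoints in $\mathcal K$, because restriction of presheaves preserves colimits.

Left Kan extension along $j$ is a natural transformation $j_!\colon M\to N\circ j$, which we regard as a functor $T\to\langle[1],\mathcal K\rangle$. By Theorem \ref{thm:haugseng} this functor sends every 1-morphism to a left adjoint, so it extends to $T^+$. The source of the extension is an extension $M^+$ of $M$, and its target is $N$ by uniqueness. For $x\in T$ we thus obtain 2-morphisms
\[
j_!\circ M^+(u)\Longrightarrow N(u)\circ j_!,
\]
which are natural in $u\in T^+(c,x)$ and invertible when $u$ comes from $T$.

Write $h$ for Yoneda embeddings, and define $e\colon T^+(c,x)\to\PSh(T(c,x))$ by $e(u)=M^+(u)(h(\id_c))$. Then $e\circ j\simeq h$. Evaluating the 2-morphisms above at $h(\id_c)$ gives a natural transformation $j_!\circ e\to h$ which is invertible on the image of $j$. For $s,t\in T(c,x)$, consider the maps
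\[
\Map(s,t)\xrightarrow{\ j\ }\Map(js,jt)\xrightarrow{\ e\ }\Map(ejs,ejt)\xrightarrow{\ j_!\ }\Map(j_!ejs,j_!ejt).
\]
By the Yoneda lemma, the composite of the first two is an equivalence, and so is the composite of the last two. The first map is therefore an equivalence by two-out-of-six.
\end{proof}

\subsection{Words}

In this subsection, $\theta$ is an object of $\Theta_2$ or $\partial D_2$. The 1-morphisms of $\theta$ are freely generated by those between consecutive objects. A \emph{word} is a composable string in $L\theta$ of iterated adjoints of these generators. We write $|w|$ for the length of a word $w$.

\begin{lemma}\label{lem:words}
The following statements hold.
\begin{enumerate}
\item Every object of $L\theta$ is equivalent to an object of $\theta$, and every 1-morphism between objects of $\theta$ is equivalent to a word.
\item Equivalent words have the same length. If $f$ is the generator of $L[1]$, then $f_i\simeq f_j$ implies $i=j$.
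\item The functor $\theta\to L\theta$ is an equivalence on spaces of objects, and it is a monomorphism.
\item The endomorphism $f\mapsto w$ of $L[1]$ is invertible if and only if $|w|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the objects of $\theta$ together with the full subcategories of the mapping categories of $L\theta$ spanned by the words. Their completion is a 2-category $S$ with functors $\theta\to S\to L\theta$. An adjoint of a word is a word, so $S\in\A$. Hence $S\to L\theta$ has a section under $\theta$, which proves (1).

Let $V$ be the delooping of the monoidal category of finite-dimensional rational vector spaces, which lies in $\A$. Consider the functor $\theta\to V$ sending each generating 1-morphism to $\mathbb Q^2$ and each 2-morphism to an identity. Its extension to $L\theta$ sends $w$ to a vector space of dimension $2^{|w|}$, so length is an invariant.

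For the second part of (2) we use an example of Lambek \cite{Lambek}. The monotone maps $\Z\to\Z$ which are unbounded above and below form an ordered monoid with adjoints, in which $f_2(m)=f(m+1)-1$. For $f(m)=2m$ we obtain $f_{2k}(m)=2m+k$, and these maps are distinct. Letters of different parity in $L[1]$ have different sources, so (2) follows.

An invertible word has length zero. Thus distinct objects of $\theta$ remain inequivalent in $L\theta$, and their only automorphisms are identities. These identities have contractible automorphism spaces by Theorem \ref{thm:ff}. This proves the first part of (3), and the second follows from Theorem \ref{thm:ff} again.

Finally, lengths multiply when endomorphisms of $L[1]$ are composed, and $f\mapsto f_i$ has the inverse $f\mapsto f_{-i}$. This proves (4).
\end{proof}

\section{The automorphisms of \texorpdfstring{$\A$}{A}}\label{sec:aut}

\subsection{Automorphisms of the identity}

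\begin{proposition}\label{prop:identity}
The space $\Aut(\id_{\A})$ is discrete, and the map $\pi_1O(2)\to\pi_0\Aut(\id_{\A})$ is an isomorphism.
\end{proposition}

\begin{proof}
A natural automorphism $\varphi$ is the identity on objects, as these are functors out of the terminal object. By Lemma \ref{lem:words} it sends the generator $f$ of $L[1]$ to $f_{2k}$ for a unique $k\in\Z$, which we call its \emph{degree}. By naturality the same formula holds for every 1-morphism of every $T\in\A$, so the degree is additive. By Theorem \ref{thm:action}, a generator of $\pi_1O(2)$ has degree one. It remains to show that the automorphisms of degree zero form a contractible space.

Let $i\colon\Theta_2\to\Cat_2$ be the inclusion. Since $L$ is a localisation and $\Theta_2$ is dense, we have
\[
\Nat(\id_{\A},\id_{\A})\simeq\Nat(Li,Li)\simeq\Nat(i,Li).
\]
By Lemma \ref{lem:words}, the map $\Nat(i,i)\to\Nat(i,Li)$ is a monomorphism. Its image consists of the transformations whose components factor through $\theta\subset L\theta$. An automorphism of degree zero preserves the 1-morphisms of $\theta$ up to equivalence, so it lies in this image by Theorem \ref{thm:ff}.

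The space $\Nat(i,i)$ is a set. Any of its elements is the identity on objects and on 1-morphisms, by naturality with respect to maps out of $[0]$ and $[1]$. It is then the identity, since the mapping categories of each $\theta$ are posets.
\end{proof}

\subsection{Autoequivalences}

We fix an autoequivalence $F$ of $\A$ and write $T'=F^{-1}(T)$. As in \cite{Toen,BSP}, we proceed by showing that $F$ preserves the free cells. The functor $F$ preserves the terminal object, so $T$ and $T'$ have the same space of objects.

\begin{definition}
A morphism $S\to T$ in $\A$ is a \emph{cover} if, for every $T_1\to T$, the pullback $S\times_TT_1\to T_1$ does not factor through a proper subobject of $T_1$.
\end{definition}

Covers are preserved by $F$ and by $F^{-1}$. A morphism which is surjective on $\pi_0\Map(D_2,-)$ is a cover. Indeed, this property is stable under pullback, and a subobject which contains every 2-morphism is everything.

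\begin{lemma}\label{lem:arrow}
There is an equivalence $F(L[1])\simeq L[1]$ compatible with the two objects.
\end{lemma}

\begin{proof}
We first show that every cover $S\to L[1]$ has a section. The composites of 1-morphisms in its image span a locally full subobject which lies in $\A$, and the cover factors through this subobject. So the generator $f$ is such a composite. By Lemma \ref{lem:words}, one of the factors is $f$ and the others are identities. Hence $f$ lifts to $S$, which gives the section.

It follows that every cover of $K=F(L[1])$ has a section. Moreover, $K$ has two objects and $\Map(K,-)$ preserves coproducts, because the same is true for $L[1]$. The map $\coprod LD_2\to K$ indexed by $\pi_0\Map(D_2,K)$ is a cover. Therefore $K$ is a retract of $LD_2$.

Let $e$ be the corresponding idempotent of $LD_2$. It fixes both objects, so $e(f)$ and $e(g)$ are words of positive length. Suppose that $|e(f)|\leq|e(g)|$, the other case being the same. Then
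\[
|e(f)|=|e(e(f))|\geq|e(f)|^2,
\]
and so $|e(f)|=1$. Consider the composite
\[
L[1]\xrightarrow{\ f\ }LD_2\longrightarrow K\longrightarrow LD_2\longrightarrow L[1],
\]
where the last map collapses the 2-morphism. It is given by a word of length one, so it is invertible. Thus $L[1]$ is a retract of $K$.

Applying $F^{-1}$, we see that $F^{-1}(L[1])$ is a retract of $L[1]$ with two objects. The corresponding idempotent is a word of positive length $\ell$ with $\ell^2=\ell$, so it is invertible. Hence $F^{-1}(L[1])\simeq L[1]$. We can arrange that the equivalence respects the objects, because the automorphism $f\mapsto f_1$ exchanges them.
\end{proof}

We fix such an equivalence. It gives a natural equivalence $f\mapsto f'$ between the spaces of 1-morphisms of $T$ and of $T'$, compatible with sources and targets.

\begin{lemma}\label{lem:compose}
We have $\id'\simeq\id$ and $(gf)'\simeq g'f'$. After composing $F$ with $(-)^{\co}$ if necessary, we also have $(f^R)'\simeq(f')^R$.
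\end{lemma}

\begin{proof}
The statement about identities follows by naturality from the case $T=[0]$. For composites it suffices to consider the generators $f,g$ of $L[2]$. We have $g'f'\simeq w'$ for some word $w$. Collapsing $g$ to an identity shows that the letters $f_i$ occurring in $w$ compose to $f$. By Lemma \ref{lem:words} there is exactly one such letter, namely $f_0$. The same holds for $g$, so $w=gf$.

Taking right adjoints in $T'$ is an invertible natural operation on 1-morphisms which exchanges source and target. By Lemma \ref{lem:words}, there is an odd integer $m$ with $(f')^R\simeq(f_m)'$. Conjugation by $F$ therefore takes a natural automorphism of degree one to a natural automorphism of degree $m$. Since conjugation is an automorphism of $\pi_0\Aut(\id_{\A})\cong\Z$, we have $m=\pm1$. Composing with $(-)^{\co}$ changes the sign of $m$.
\end{proof}

From now on we assume that $(f^R)'\simeq(f')^R$. Lemma \ref{lem:arrow} also gives an equivalence $F(L\partial D_2)\simeq L\partial D_2$, by taking a pushout.

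\begin{lemma}\label{lem:cell}
There is an equivalence $F(LD_2)\simeq LD_2$ under $L\partial D_2$.
\end{lemma}

\begin{proof}
Let $T=LD_2$. Inside $\Fun(T^{\op},\Cat_1)$, consider the full sub-2-category $T_1$ spanned by the representable functors and by the object $\hat x=T(-,x)\times[1]$. It contains the inclusions $i_0,i_1\colon x\to\hat x$, the projection $p\colon\hat x\to x$, and the 1-morphism $a\colon\hat x\to y$ which classifies $f\Rightarrow g$. These satisfy
\[
p^R\simeq i_1,\qquad pi_0\simeq\id,\qquad ai_0\simeq f,\qquad ai_1\simeq g.
\]
Put $U=LT_1$. The functor $T\to U$ is locally fully faithful by the Yoneda lemma and Theorem \ref{thm:ff}.

By Lemma \ref{lem:compose}, the four relations also hold for the corresponding 1-morphisms of $U'$. The unit of the adjunction $p'\dashv i_1'$ thus gives a 2-morphism
\[
f'\simeq a'i_0'\Longrightarrow a'i_1'p'i_0'\simeq g'
\]
in $U'$. In other words, the composite $L\partial D_2\to T\to U$ extends to a functor $F(LD_2)\to U$.

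By Lemma \ref{lem:words}, the map $L\partial D_2\to LD_2$ is an equivalence on spaces of objects and is surjective on 1-morphisms. Its image under $F$ has the same properties, since $F$ preserves $[0]$ and $L[1]$. Such a map has the left lifting property against locally fully faithful functors. We therefore obtain a functor $F(LD_2)\to LD_2$ under $L\partial D_2$. The same argument for $F^{-1}$ gives a functor in the opposite direction.

By Theorem \ref{thm:ff}, the space of 2-morphisms $f\Rightarrow g$ in $LD_2$ is contractible. So every endomorphism of $LD_2$ under $L\partial D_2$ is the identity, and the same then holds for $F(LD_2)$. Our two functors are thus mutually inverse.
\end{proof}

\begin{theorem}\label{thm:main}
The map $BO(2)\to B\Aut(\A)$ of Theorem \ref{thm:action} is an equivalence.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:identity}, the map $O(2)\to\Aut(\A)$ is an equivalence on identity components. It is injective on $\pi_0$, because conjugation by a reflection acts nontrivially on $\pi_1$. To prove surjectivity we must show that $F\simeq\id$ under our standing assumption.

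Every $\theta\in\Theta_2$ is a colimit of globes, so Lemmas \ref{lem:arrow} and \ref{lem:cell} give equivalences $L\theta\simeq FL\theta$. They exhibit $\theta$ as a subobject of $FL\theta$. Let $\varphi\colon\theta_1\to\theta_2$ be any morphism of $\Theta_2$. By Lemma \ref{lem:compose}, the functor $FL(\varphi)$ agrees with $\varphi$ on the objects and, up to equivalence, on the 1-morphisms of $\theta_1$. By Theorem \ref{thm:ff} it therefore carries $\theta_1$ into $\theta_2$. The restriction is $\varphi$, since the mapping categories of $\theta_2$ are posets.

These subobjects thus form a subfunctor of $FLi$. Its values are gaunt, so it is an ordinary functor, and we have just identified it with $i$. The resulting natural transformation $i\to FLi$ induces an equivalence $Li\simeq FLi$. By density $L\simeq FL$, and hence $F\simeq\id$.
\end{proof}

\section{The action of \texorpdfstring{$O(3)$}{O(3)}}\label{sec:three}

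In this section $\otimes$ is the Gray tensor product on $\Cat_3$ \cite{Campion}, and we keep our notation for its internal homs. We use the following standard properties \cite{Campion,Masuda}.
\begin{itemize}
\item The 3-categories $[a]\otimes[b]\otimes[c]$ are the strict ones.
\item Internal homs into a 2-category agree with those of $\Cat_2$.
\item The fibre of $T^{[1]}\to T\times T$ over $(x,y)$ is $T(x,y)$, up to a duality. The same holds for $\langle[1],T\rangle$.
\end{itemize}
A 3-category $T$ lies in $\A_3$ if $\iota_2T$ and all the $T(x,y)$ lie in $\A_2$. We need one further result, which is the main theorem of \cite{Loubaton} applied to the filtrations $\iota_2T\to T$.

\begin{theorem}[\cite{Loubaton}]\label{thm:loubaton}
The functor $\Cat_3\to\Fun(\Delta^{\op},\Cat_2)$ given by $T\mapsto\iota_2(T^{[\bullet]})$ is fully faithful.
\end{theorem}

\subsection{The symmetries of a cube}

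The next lemma is closely related to the description of adjoints in lax arrow categories given in \cite{JFS,Masuda}.

\begin{lemma}\label{lem:arrows}
If $T\in\A_3$, then $\iota_2(T^{[a]})$ and $\iota_2\langle[a],T\rangle$ lie in $\A_2$.
\end{lemma}

\begin{proof}
The two cases are dual and $\A_2$ is closed under limits, so it suffices to treat $T^{[1]}$. A 1-morphism $u\to v$ in this 3-category is a triple $(s,t,\phi\colon tu\Rightarrow vs)$. As in the proof of Proposition \ref{prop:mates}, it factors as
\[
u\xrightarrow{\ \delta_t\ }tu\xrightarrow{\ \beta_\phi\ }vs\xrightarrow{\ \gamma_s\ }v,
\]
where $\delta_t=(\id,t,\id)$, $\beta_\phi=(\id,\id,\phi)$ and $\gamma_s=(s,\id,\id)$. The 1-morphism $\beta_\phi$ lies in a fibre of $T^{[1]}\to T\times T$, so it has both adjoints.

Let $l\dashv r$ be an adjunction with unit $\eta$ and counit $\epsilon$. The following two facts are instances of the triangle identities. They can be checked in the gaunt 2-category $[1]\vee\Adj$.
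\begin{itemize}
\item The 1-morphism $\delta_r\colon u\to ru$ has the left adjoint $\lambda_u=(\id,l,\epsilon u)\colon ru\to u$, with unit and counit given by $\eta$ and $\epsilon$.
\item The 1-morphism $\delta_l\colon u\to lu$ is the composite $\lambda_{lu}\circ\beta_{\eta u}$.
\end{itemize}
Taking $r=t$ in the first fact shows that $\delta_t$ has a left adjoint. Taking $l=t$ in the second writes $\delta_t$ as a composite of two 1-morphisms with right adjoints.

Similarly, $\gamma_r\colon vr\to v$ has the left adjoint $\lambda'_v=(l,\id,v\eta)$, and $\gamma_l=\beta_{v\epsilon}\circ\lambda'_{vl}$. So $\gamma_s$ has both adjoints as well.
\end{proof}

Let $W=O(1)\wr\Sigma_3\subset O(3)$ be the symmetry group of the cube. It acts on $\PSh(\Delta^3)$ by permuting and reversing coordinates. Let $H=O(1)\times O(2)\subset O(3)$.

\begin{proposition}\label{prop:glue}
There is a map
\[
BH\amalg_{B(H\cap W)}BW\longrightarrow B\Aut(\A_3)
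\]
for which the functor $T\mapsto\iota_2(T^{[\bullet]})$ from $\A_3$ to $\Fun(\Delta^{\op},\A_2)$ is $H$-equivariant.
\end{proposition}

\begin{proof}
Consider the functor $\A_3\to\PSh(\Delta^3)$ which sends $T$ to
\[
\Map([a]\otimes[b]\otimes[c],T)\simeq\Sq\bigl(\iota_2(T^{[a]})\bigr)_{b,c}\simeq\Sq\bigl(\iota_2\langle[c],T\rangle\bigr)_{a,b}.
\]
It is fully faithful by Theorems \ref{thm:loubaton} and \ref{thm:sq}. Let $\mathcal B$ be its essential image.

By Lemma \ref{lem:arrows}, $\mathcal B$ is contained in $\Fun(\Delta^{\op},\Sq(\A_2))$. The group $H$ acts on the latter by Theorem \ref{thm:action}, and this extends the action of $H\cap W$ by permuting and reversing coordinates. The connected group $SO(2)$ preserves every full subcategory which is closed under equivalences. In particular, $\mathcal B$ is invariant under the quarter turn in the coordinates $(b,c)$. The second description of our functor shows in the same way that $\mathcal B$ is invariant under the quarter turn in the coordinates $(a,b)$.

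The duality which reverses all cells preserves $\A_3$ and commutes with the strict Gray tensor product. So $\mathcal B$ is also invariant under $-1\in W$. These three elements generate $W$.

The group $H$ is generated by $SO(2)$ and $H\cap W$, so it preserves $\mathcal B$ too. We have obtained actions of $H$ and of $W$ on $\mathcal B\simeq\A_3$ which agree on $H\cap W$.
\end{proof}

\subsection{Extension to the orthogonal group}

Up to a factor $B\Z/2$, the pushout above is the one used by Dwyer, Miller and Wilkerson to decompose $BSO(3)$ at the prime $2$ \cite{DMW}.

\begin{lemma}\label{lem:section}
The map $BH\amalg_{B(H\cap W)}BW\to BO(3)$ has a section which restricts on $BH$ to the inclusion of the first summand.
\end{lemma}

\begin{proof}
The fibre of this map is the homotopy pushout $X$ of the diagram
\[
O(3)/H\longleftarrow O(3)/(H\cap W)\longrightarrow O(3)/W.
\]
These three spaces are $\mathbb{RP}^2$, $S^3/Q$ and $S^3/G$. Here $G$ is the binary octahedral group and $Q\subset G$ is a generalised quaternion group of order $16$ and index $3$.

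The map $Q\to\pi_1\mathbb{RP}^2$ is surjective, with cyclic kernel of order $8$. This kernel normally generates $G$, because it contains $-1$ and the $4$-cycles generate $\Sigma_4=G/\{\pm1\}$. So $X$ is simply connected by van Kampen's theorem.

In the Mayer--Vietoris sequence, the map on first homology groups is a map $(\Z/2)^2\to\Z/2\oplus\Z/2$. It is surjective since $H_1(X)=0$, and hence bijective. The second homology groups of the three spaces vanish, and the map on third homology groups is multiplication by $3$ on $\Z$. Thus the reduced homology of $X$ is $\Z/3$ in degree three. It follows that all homotopy groups of $X$ are finite $3$-groups.

The obstructions to extending the given section from $BH$ to $BO(3)$ lie in the groups $H^{k+1}(BO(3),BH;\pi_kX)$, with local coefficients. The map $BH\to BO(3)$ has fibre $\mathbb{RP}^2$, which is $\Z[1/2]$-acyclic. These groups therefore vanish by the Serre spectral sequence.
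\end{proof}

\begin{theorem}\label{thm:three}
There is a map $BO(3)\to B\Aut(\A_3)$ for which the functor $T\mapsto\iota_2(T^{[\bullet]})$ from $\A_3$ to $\Fun(\Delta^{\op},\A_2)$ is $O(1)\times O(2)$-equivariant.
\end{theorem}

\begin{proof}
Compose the section of Lemma \ref{lem:section} with the map of Proposition \ref{prop:glue}.
\end{proof}

\end{document}
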